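\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\bE{{\bf E}}\def\bF{{\bf F}}\def\bG{{\bf G}}\def\bT{{\bf T}}
\def\ff{{\bf f}}\def\bh{{\bf h}}\def\bp{{\bf p}}\def\bs{{\bf s}}
\def\bt{{\bf t}}\def\bu{{\bf u}}\def\bx{{\bf x}}\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\cA{{\cal A}}\def\cG{{\cal G}}\def\cK{{\cal K}}\def\cT{{\cal T}}
\def\cY{{\cal Y}}\def\cZ{{\cal Z}}
\def\fS{{\mathfrak S}}\def\fs{{\mathfrak s}}
\def\fM{{\mathfrak M}}\def\fB{{\mathfrak B}}
\def\card{\mathop{\rm card}}
\def\pro{\noindent{\bf Proof. }}

\begin{document}
\title{A Duffin--Schaeffer theorem for primitive points on complete intersections}
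\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{ABSTRACT}
\medskip

We study the inequality $|q\xi-\bp|<\psi(q)$ when the real point $\xi$ and the
reduced fraction $\bp/q$ both lie on a smooth hypersurface of degree $d\ge3$, or
on a smooth intersection of several hypersurfaces of one degree $d\ge2$. In large
dimension we prove a zero-one law of Duffin--Schaeffer type for an arbitrary
function $\psi$, together with an asymptotic formula for the number of solutions.
The points with a single denominator are shown to be equidistributed in almost
all balls down to the optimal scale, where their variance is that of a Poisson
process. As an application, for almost all proportions $\xi$, every large integer
$N$ is a sum $x_1^d+\cdots+x_n^d$ with $|x_i-\xi_iN^{1/d}|<N^{O_d(1/n)}$.

\section{Introduction}

We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance to the
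nearest integer point, and $e(x)=\exp(2\pi ix)$. The set of primitive points of
$\Z^{n+1}$ is denoted by $P(\Z^{n+1})$. A system of $R$ forms is called
non-singular if its Jacobian matrix has rank $R$ at each non-trivial complex zero.

Let $\bF=(F_1,\dots,F_R)$ be a system of integral forms of degree $d$ in $x_0$ and
$\bx=(x_1,\dots,x_n)$. Put $\ff(\bx)=\bF(1,\bx)$, $\bG(\bx)=\bF(0,\bx)$ and
$$
k=n-R,\qquad m=Rd,\qquad \nu=n-m.
$$
Throughout the paper, $\bF$ and $\bG$ are non-singular, and
$$
R(d-1)\ge2,\qquad k\ge 2^{d+9}m^6. \leqno{(1.1)}
$$
Thus $\bF$ defines a smooth complete intersection $X\subset{\mathbb P}^n$ of
dimension $k$, transversal to the hyperplane at infinity. The first inequality
only excludes linear spaces and quadric hypersurfaces. We assume that the manifold
$$
V=\{\xi\in\R^n:\ff(\xi)=0\}
$$
is non-empty, and equip it with the Leray measure $\sigma$, given by
$\int g\,d\sigma=\lim_{\epsilon\to0}(2\epsilon)^{-R}\int_{|\ff|<\epsilon}g$.
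This measure has a smooth positive density with respect to the $k$-dimensional
volume, and
$$
c(\xi)=\lim_{\delta\to0}\delta^{-k}\sigma\{\xi'\in V:|\xi'-\xi|<\delta\}
$$
is a positive continuous function on $V$. Finally, $\cA$ is the set of $q\in\N$
such that, for every prime $p$, the system $\bF$ has a primitive zero $(q,\bx)$
in $\Z_p^{n+1}$. We shall see that $\cA$ is a union of residue classes, non-empty
as soon as $X$ has a point in every $\Q_p$.

Dani, Laurent and Nogueira \cite{DLN} proved theorems of Khintchine--Groshev type
in which the solutions must satisfy coprimality conditions, and $\psi$ a
monotonicity condition. Their results were strengthened by Allen and Ram\'\i rez
\cite{AR}. Our aim is to treat the much stronger constraint that the solutions
satisfy diophantine equations, and to do so for every function $\psi$.

\begin{theorem}\label{thm1}
Let $\psi:\N\to[0,\infty)$ be any function. If
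$$
\sum_{q\in\cA}\frac{\psi(q)^k}{q^{R(d-1)}}=\infty, \leqno{(1.2)}
$$
then for almost every $\xi\in V$ there are infinitely many
$(q,\bp)\in P(\Z^{n+1})$ with $q\ge1$ and
$$
\bF(q,\bp)=0,\qquad |q\xi-\bp|<\psi(q). \leqno{(1.3)}
$$
If the series converges, there are only finitely many for almost every $\xi\in V$.
\end{theorem}

The theorem remains true for $|q\xi-\bp-\by|<\psi(q)$, with any fixed
$\by\in\R^n$, because replacing $\psi$ by $\max(\psi\pm|\by|,0)$ does not affect
(1.2).

When there are no equations, the corresponding statement is the Duffin--Schaeffer
conjecture, proved by Pollington and Vaughan \cite{PV} for $n\ge2$ and by
Koukoulopoulos and Maynard \cite{KoMa} for $n=1$. Theorems of Khintchine type are
known on spheres \cite{KlMe}, on quadrics \cite{FKMS}, on flag varieties
\cite{Sax} and on other homogeneous varieties \cite{GGN}. Their proofs rest on a
group action, as do those of \cite{DLN}. No such action is available on $X$.

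We can also count the solutions. Call a real number $q\ge1$ a \emph{level} if the
polynomials $\bF(q,\cdot)$ have integer coefficients. Every positive integer is a
level, and so is $N^{1/d}$, for $N\in\N$, when $\bF=\bG(\bx)-x_0^d$. For a level
$q$ put
$$
\fS(q)=\prod_p\fs_p(q),\qquad
\fs_p(q)=\lim_{j\to\infty}p^{-jk}\card\{\bx \bmod p^j:\bF(q,\bx)\equiv0\}.
$$
For $q\in\N$, define $\fS^*(q)=\prod_p\fs_p^*(q)$ in the same way, counting only
those $\bx$ with $(q,\bx)\not\equiv0\bmod p$. We shall see that $\fS^*(q)\asymp1$
on $\cA$, and that $\fS^*$ vanishes elsewhere.

\begin{theorem}\label{thm2}
Suppose that $(1.2)$ holds and that $\psi(q)=o(q)$. For almost every $\xi\in V$,
the number of primitive solutions of $(1.3)$ with $1\le q\le Q$ is asymptotic to
$$
c(\xi)\sum_{q\le Q}\fS^*(q)\frac{\psi(q)^k}{q^{R(d-1)}}\qquad\mbox{as }Q\to\infty.
$$
\end{theorem}

Our third result concerns one level at a time. Put
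$$
V_q=\{\bp/q:\bp\in\Z^n,\ \bF(q,\bp)=0\},\qquad
N_q(\xi,\delta)=\card\{\xi'\in V_q:|\xi'-\xi|<\delta\}.
$$
A compact part of $V$ contains $O(q^\nu)$ points of $V_q$. Hence most balls of
radius $\delta$ are empty when $q^\nu\delta^k$ is small. It turns out that this is
the only restriction on $\delta$.

\begin{theorem}\label{thm3}
Let $q$ tend to infinity through levels, let $\delta=\delta_q$ tend to $0$, and
put $M=q^\nu\delta^k$.

{\rm (i)} If $M\gg1$, then for every smooth compactly supported $\omega\ge0$,
$$
\int\big(N_q(\xi,\delta)-\fS(q)c(\xi)M\big)^2\omega(\xi)\,d\sigma(\xi)
=\fS(q)M\int c\,\omega\,d\sigma+o(M^2).
$$

{\rm (ii)} If $q\delta\ge q^{\vartheta}$, where $\vartheta=2^{d+9}dm^4/k$, then
for almost every $\xi\in V$,
$$
N_q(\xi,\delta)=\big(\fS(q)c(\xi)+o(1)\big)M.
$$
\end{theorem}

For $M\asymp1$, assertion (i) says that the variance is asymptotically the mean,
as for a Poisson process. For $M\to\infty$, however slowly, it gives
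equidistribution in almost all balls. Poisson behaviour of the variance was
conjectured for the two-dimensional sphere by Bourgain, Rudnick and Sarnak
\cite{BRS}. Using modular forms, Sardari \cite{Sar} bounded the variance to within
a factor $q^\epsilon$ for definite quadratic forms in an even number of variables.

Here are two applications. The first covers, among others, prime denominators
($b=1$) and powers of a fixed prime ($b=0$), provided that infinitely many of them
lie in $\cA$. For the latter case on homogeneous varieties, see \cite{GGN,Sar}.

\begin{corollary}
Let ${\cal B}\subset\cA$ be infinite and let
$b=\inf\{s:\sum_{q\in{\cal B}}q^{-s}<\infty\}$. Consider the set of $\xi\in V$ such
that $|\xi-\bp/q|<q^{-\tau}$ for infinitely many reduced $\bp/q\in V$ with
$q\in{\cal B}$. It has full measure if $\tau<(\nu+b)/k$, and has Hausdorff
dimension $(\nu+b)/\tau$ otherwise.
\end{corollary}

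\pro
The first assertion is Theorem~\ref{thm1} with $\psi(q)=q^{1-\tau}$ on $\cal B$
and $\psi=0$ elsewhere. The mass transference principle \cite{BV}, applied in
charts, converts it into the lower bound for the dimension. For the upper bound,
cover by $O(q^\nu)$ balls of radius $q^{-\tau}$ for each $q\in{\cal B}$.
\qed

\medskip

The second application is to Waring's problem with almost proportional summands,
which goes back to Wright \cite{WrA}. Given a point $\xi$ of
$V^+=\{\xi\in(0,1)^n:\xi_1^d+\cdots+\xi_n^d=1\}$, one seeks positive integers with
$$
x_1^d+\cdots+x_n^d=N,\qquad |x_i-\xi_iN^{1/d}|<W\quad(1\le i\le n). \leqno{(1.4)}
$$
For equal proportions and large $n$, Daemen \cite{Dae} reached $W$ of order
$N^{1/(2d)}$, and Wright \cite{WrB} had shown that this order cannot be lowered,
whatever the value of $n$. For typical proportions the exponent tends to zero
with $1/n$.

\begin{corollary}
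Let $d\ge3$ and $n>2^{d+9}d^6$.

{\rm (i)} For almost every $\xi\in V^+$, the system $(1.4)$ is soluble for all
large $N$ with $W=N^{2^{d+9}d^4/(n-1)}$.

{\rm (ii)} As $N\to\infty$, the proportion of $\xi\in V^+$ for which $(1.4)$ is
soluble tends to $1$ if $W^{n-1}/N^{1-1/d}\to\infty$, and to $0$ if
$W^{n-1}/N^{1-1/d}\to0$.
\end{corollary}

\pro
Apply Theorem~\ref{thm3}, and the remark preceding it, to the form
$x_1^d+\cdots+x_n^d-x_0^d$ with $q=N^{1/d}$ and $\delta=W/q$. We may decrease $W$
so that $\delta\to0$. Here $M=W^{n-1}/N^{1-1/d}$, and $\fS(q)\gg1$ by Theorem~4.6
of \cite{Va}.
\qed

\medskip

The three theorems follow from one asymptotic formula, Theorem~\ref{pairs}, which
counts the pairs of close points of $V_q\times V_{q'}$ uniformly in $q$ and $q'$.
At the critical scale a given point has a bounded expected number of neighbours,
so the two points must vary together. Their closeness confines each pair of
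coordinates $(x_i,y_i)$ to one and the same thin parallelogram. A reduced basis of
$\Z^2$ turns this parallelogram into a box, to which Birch's form of the circle
method \cite{Bi} applies. The box is very lopsided when $q'/q$ is near a rational
number of small height. This case includes $q=q'$, and cannot be discarded when
$\psi$ is arbitrary. We handle it by a second differencing argument, and by the
fact that no homothety of positive ratio and no translation preserves $X$, apart
from the identity.

Several tools are borrowed. Weyl differencing in two blocks of variables follows
Brandes \cite{BrA}, and fixing the short block outside a locus of small rank is
modelled on her work \cite{BrB} on lines. The descent from degree $d$ to degree
$d-1$ is in the spirit of Browning and Heath-Brown \cite{BH}. A related count, of
points on the tangent bundle, is due to Browning and Sawin \cite{BS}. The bound
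in (1.1) is much larger than Birch's, by a factor polynomial in $R$ and $d$, and
we have not tried to optimise it.

Sections~2 and~3 set up the circle method in the form we need. Section~4 deals
with local densities and single points. Pairs are counted in Sections~5 and~6,
and the theorems are deduced in Section~7.

\section{A general major arc estimate}

We fix the constants
$$
K=\frac{k}{2^{d+5}m^3},\qquad \eta=\frac K{9m},\qquad \rho=2^dK.
$$
By (1.1) we have $m\ge3$ and $K\ge16m^3$. A \emph{test function} is a smooth
function supported in a fixed compact set, with a fixed bound for each of its
derivatives. It may depend on parameters, as long as these bounds do not. Implied
constants depend only on $\bF$, on the fixed compact sets and on these bounds.

If a polynomial map $\Phi$ is a submersion at each of its real zeros, we write
$\sigma_\Phi$ for the Leray measure on its zero set. A compact set of such maps,
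of degree at most $d$, is called a \emph{regular family}. Observe that, over any
field of characteristic $0$,
$$
\partial\bF/\partial\bx\ \mbox{ has rank $R$ at every non-trivial zero of }\bF.
\leqno{(2.1)}
$$
Indeed, for $x_0=0$ this is the non-singularity of $\bG$, and for $x_0\ne0$
Euler's identity expresses $\partial\bF/\partial x_0$ through the other columns.
Now put
$$
\Phi_{\xi,\delta}(\bz)=\frac{\ff(\xi+\delta\bz)-\ff(\xi)}{\delta},\qquad
\Phi_\delta(\xi,\bz)=\big(\ff(\xi),\Phi_{\xi,\delta}(\bz)\big),
$$
extended to $\delta=0$ by continuity. By (2.1), the maps $\Phi_{\xi,\delta}$ form
a regular family when $0\le\delta\le1$ and $\xi$ ranges over a compact part of
$V$. So do the maps $\Phi_\delta$, whose Jacobian matrices are block triangular.

\begin{lemma}\label{smooth}
Let $g$ be a test function on $\R^n\times\R^n\times\R^l$, where $l\ge0$, and let
$0<\delta\le1$. Then
$$
(\xi,\zeta)\longmapsto
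\delta^{-k}\int g\Big(\xi,\frac{\xi'-\xi}{\delta},\zeta\Big)\,d\sigma(\xi')
$$
is the restriction to $V\times\R^l$ of a test function.
\end{lemma}

\pro
The expression equals $\int g(\xi,\bz,\zeta)\,d\sigma_{\Phi_{\xi,\delta}}(\bz)$.
By the implicit function theorem and compactness, the relevant part of the zero
set of $\Phi_{\xi,\delta}$ is covered by finitely many charts which depend
smoothly on $(\xi,\delta)$, up to $\delta=0$. Hence all derivatives along
$V\times\R^l$ are bounded. We extend the function off $V$ by means of a tubular
neighbourhood.
\qed

\medskip

Consider now a map $\bE:\R^N\to\R^s$ given by integral polynomials, where $N\le2n$
and $s\le2R$, and a weight $w$ on $\R^N$. Suppose that
$$
\bE(A\bz+{\bf c})=B\Phi(\bz),\qquad w(A\bz+{\bf c})=g(\bz),
$$
where $A$ and $B$ are invertible matrices, $\Phi$ lies in a fixed regular family
and $g$ is a test function. Only the values of $g$ on the zeros of $\Phi$ matter
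in our counting problems. After multiplying $g$ by a fixed cut-off function of
$\Phi$, we may and always shall assume that $\Phi$ is uniformly a submersion on
the support of $g$. Put
$$
S(\alpha)=\sum_{\bx\in\Z^N}w(\bx)e(\alpha\cdot\bE(\bx)),\qquad
\cG(\alpha_0)=r^{-N}\sum_{\bx\bmod r}e(\alpha_0\cdot\bE(\bx)),
$$
for $\alpha\in(\R/\Z)^s$ and for $\alpha_0\in(\Q/\Z)^s$ of order $r$. Let
$\fM(H,H')$ be the set of points $\alpha_0+\theta$ such that $\alpha_0$ has order
at most $H$ and $|B^t\theta|\le H'$.

\begin{proposition}\label{major}
Suppose that $\cG(\alpha_0)\ll r^{-K}$, that $H$ is large, that $H\le H'\le H^5$,
and that $|A^{-1}|,|B^{-1}|\ll(H^3H')^{-1}$. Then
$$
\int_{\fM(H,H')}S=\sum_{\alpha_0\in(\Q/\Z)^s}\cG(\alpha_0)\int w\,d\sigma_{\bE}
+O\Big(\Big|\frac{\det A}{\det B}\Big|H^{-K/2}\Big).
$$
\end{proposition}

\pro
On each arc $|\theta|\ll H^{-3}$, so the arcs are disjoint. Put $\tau=B^t\theta$
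and apply Poisson summation modulo $r$ to $S(\alpha_0+\theta)$. The term with
frequency $\bh\ne0$ has modulus at most
$$
|\det A|\,\Big|\int g(\bz)\,e\big(\tau\cdot\Phi(\bz)-\bz\cdot A^t\bh/r\big)\,d\bz\Big|.
$$
Since $|\tau|\le H'$ and $|A^t\bh|/r\gg H^2H'|\bh|$, integration by parts bounds
this by $O_J(|\det A|(H|\bh|)^{-J})$ for every $J$. Therefore
$$
S(\alpha_0+\theta)=|\det A|\big(\cG(\alpha_0)I(\tau)+O_J(H^{-J})\big),\qquad
I(\tau)=\int g\,e(\tau\cdot\Phi).
$$
As $\Phi$ is a submersion on the support of $g$, we have
$I(\tau)\ll_J(1+|\tau|)^{-J}$, and Fourier inversion gives
$$
\int I(\tau)\,d\tau=\int g\,d\sigma_\Phi
=\Big|\frac{\det B}{\det A}\Big|\int w\,d\sigma_{\bE}.
$$
It remains to integrate over $\theta$ and to complete the sum over $\alpha_0$,
whose tail is $O(H^{s+1-K})$.
\qed

\section{Extension of a lemma of Birch}

We need Birch's version of Weyl's inequality for boxes with unequal sides. Let
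$\bT=(T_1,\dots,T_R)$ be a system of symmetric $\ell$-linear forms on $\C^n$, where
$1\le\ell\le d$. Denote by $\cY(\bT)$ the set of
$(\bh_1,\dots,\bh_{\ell-1})\in(\C^n)^{\ell-1}$ for which the $R$ linear forms
$T_i(\bh_1,\dots,\bh_{\ell-1},\cdot)$ are linearly dependent. When $\ell=1$, this
set is a point or is empty. The empty set has infinite codimension.

We use two standard facts. First, an algebraic set of dimension $j$, defined by
equations of bounded degree, has $O(U^j)$ integer points of norm $O(U)$, for
$U\ge1$. Second, Davenport's shrinking lemma (Lemma~12.6 in \cite{Dav}) states
that for a real symmetric $n\times n$ matrix $C$, and for $L>2$,
$0<\epsilon\le1/L$ and $0<z\le1$,
$$
\card\{|\bh|<L:\|C\bh\|<\epsilon\}\ll_n
z^{-n}\card\{|\bh|<zL:\|C\bh\|<z\epsilon\}, \leqno{(3.1)}
$$
where $\bh$ ranges over $\Z^n$.

\begin{proposition}\label{weyl}
Let $u\in\{1,2\}$ and $P_1\ge P_u\ge U\ge1$. Suppose that $\bT$ has integer
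coefficients of size $O(U)$, and that $\cY(\bT)$ has codimension at least
$\kappa$, where $0<\kappa\le n$. Let
$$
S=\sum_{\bz_1,\dots,\bz_u\in\Z^n}g(\bz_1/P_1,\dots,\bz_u/P_u)\,
e(\varphi(\bz_1,\dots,\bz_u)),
$$
where $g$ is a test function and $\varphi$ a real polynomial. Suppose that
differencing $\varphi$ by $\bh_j$ in the block $\bz_{i_j}$, for $j=1,\dots,\ell$,
always gives $\gamma\cdot\bT(\bh_1,\dots,\bh_\ell)$, where $\gamma\in\R^R$. Put
$L_j=P_{i_j}$. Then either

{\rm (i)} $S\ll(P_1\cdots P_u)^n(\log 2P_1)^n\,U^{-\kappa/2^{\ell-1}}$, or

{\rm (ii)} there is a positive integer $r\ll U^{R\ell}$ with
$\|r\gamma\|\ll U^{R\ell}/(L_1\cdots L_\ell)$.
\end{proposition}

\pro
We may assume that $U>2$ and that $L_\ell$ is the largest of the $L_j$. For
$\bh=(\bh_1,\dots,\bh_{\ell-1})$, let $J(\bh)$ be the $n\times R$ matrix whose
columns hold the coefficients of the forms $T_i(\bh,\cdot)$. Suppose that there is
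an integer point $\bh\notin\cY(\bT)$ with
$$
|\bh|<U,\qquad \|J(\bh)\gamma\|<U^\ell/(L_1\cdots L_\ell). \leqno{(3.2)}
$$
Then $J(\bh)$ has entries $O(U^\ell)$ and a non-zero minor $\pm r$ of order $R$,
and Cramer's rule gives (ii). We therefore suppose that there is no such point.

If $\ell=1$, then $\cY(\bT)$ is empty, so $\|J\gamma\|\ge U/L_1$. The phase is
affine in $\bz_{i_1}$ with gradient $J\gamma$, and Poisson summation gives (i).

Let $\ell\ge2$. Expand $g$ in a Fourier series on a cube containing its support.
This only adds linear terms to $\varphi$, so we may replace $g$ by the
characteristic function of the cube. Differencing $\ell-1$ times, with Cauchy's
inequality at each step, we get
$$
\Big|\frac{S}{(P_1\cdots P_u)^n}\Big|^{2^{\ell-1}}\ll
\frac1{(L_1\cdots L_{\ell-1})^n}\sum_{|\bh_j|\ll L_j}\ \prod_{i=1}^n
\min\Big(1,\frac1{L_\ell\|(J(\bh)\gamma)_i\|}\Big).
$$
Let $\cal N$ be the number of $\bh$ with $|\bh_j|<L_j$ for all $j$ and
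$\|J(\bh)\gamma\|<1/L_\ell$. By linearity in $\bh_1$, only $O({\cal N})$ terms of
the sum have $J(\bh)\gamma$ in a given cube of side $1/L_\ell$ modulo $\Z^n$.
Hence the sum is $O({\cal N}(\log2P_1)^n)$. Now apply (3.1) to each $\bh_j$ in
turn, with $z=U/L_j$. This shows that ${\cal N}/(L_1\cdots L_{\ell-1})^n$ is at
most a constant times $U^{-n(\ell-1)}$ times the number of solutions of (3.2).
These solutions lie in $\cY(\bT)$, so there are $O(U^{n(\ell-1)-\kappa})$ of them,
and (i) follows.
\qed

\medskip

Let $\bT_F$ be the $d$-th derivative of $\bF$, a system of symmetric $d$-linear
forms on $\C^{n+1}$. Identify $\C^n$ with the hyperplane $x_0=0$, and let $\bT_G$
be the restriction of $\bT_F$ to $\C^n$. For $\bu\in\C^{n+1}$, let $\bT_{\bu}$ be
the restriction of $\bT_F(\bu,\cdot,\dots,\cdot)$ to $\C^n$.

\begin{lemma}\label{rank}
The set $\cY(\bT_G)$ has codimension at least $k$. Moreover, there is an algebraic
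set $\cZ\subset\C^{n+1}$ of dimension at most $k/(24m^3)$ such that
$\cY(\bT_\bu)$ has codimension at least $\rho$ for every $\bu\notin\cZ$.
\end{lemma}

\pro
Consider the cone $\cY'=\{(\bu,\bh):\bh\in\cY(\bT_\bu)\}$ in
$\C^{n+1}\times(\C^n)^{d-2}$. Its section by $u_0=0$ is $\cY(\bT_G)$. Since $\bG$ is
non-singular, the $n(d-2)+R$ homogeneous equations $\bh_1=\dots=\bh_{d-2}=\bu$,
$\bG(\bu)=0$ cut this section down to the origin. Hence
$\dim\cY(\bT_G)\le n(d-2)+R$, which is the first assertion, and
$\dim\cY'\le n(d-2)+R+1$. Let $\cZ$ be the closure of the constructible set of
points $\bu$ over which the fibre of $\cY'$ has codimension less than $\rho$. Then
$\dim\cZ\le\rho+R+1$. We conclude by noting that $\rho=k/(32m^3)$ and
$R+1\le k/(96m^3)$.
\qed

\medskip

Taking $\kappa=k$ and $U=H^{1/(2m^2)}$, and noting that $k/(2^dm^2)>K$, we obtain
the case that will be used most often.

\begin{corollary}\label{weyl2}
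In Proposition~\ref{weyl} let $\bT=\bT_G$. Let $H\le P_u$ be at least a fixed
positive power of $P_1$. Then either $S\ll(P_1\cdots P_u)^nH^{-K}$, or there is a
positive integer $r\ll H^{1/(2m)}$ with
$\|r\gamma\|\ll H^{1/(2m)}/(L_1\cdots L_d)$.
\end{corollary}

\section{Some estimates for a single level}

Write $\cG_q$ for the function $\cG$ attached to $\bE=\bF(q,\cdot)$. Fix a test
function $g_0$ on $\R^n$ whose integer translates sum to $1$.

\begin{lemma}\label{series}
{\rm (i)} For every level $q$ and every $\alpha$ of order $r$, we have
$\cG_q(\alpha)\ll r^{-K}$. Moreover $\fS(q)=\sum_\alpha\cG_q(\alpha)\ll1$.

{\rm (ii)} For $q\in\N$ we have $\fS^*(q)=\sum_{j|q}\mu(j)j^{-\nu}\fS(q/j)$, where
$\mu$ is the M\"obius function.

{\rm (iii)} We have $\fS^*\asymp1$ on $\cA$ and $\fS^*=0$ outside $\cA$. The set
$\cA$ is periodic, and is non-empty if $X(\Q_p)\neq\emptyset$ for all $p$.
\end{lemma}

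\pro
i) We have $r^n\cG_q(\alpha)=\sum_\bx g_0(\bx/r)e(\alpha\cdot\bF(q,\bx))$. Apply
Corollary~\ref{weyl2} with $H=P_1=r$. For large $r$, its second alternative would
give $0<r'<r$ with $\|r'\alpha\|<1/r$, which is impossible. This proves the bound.
By orthogonality, $\fs_p(q)$ is the sum of $\cG_q(\alpha)$ over the $\alpha$ of
$p$-power order, and the Chinese remainder theorem gives the formula for $\fS(q)$.
We note that $\fs_p(q)=1+O(p^{-2})$.

ii) By homogeneity, $\fs_p(q)$ depends only on the $p$-adic valuation of $q$. If
$p\nmid q$, then $\fs_p^*(q)=\fs_p(q)$. If $p\mid q$, the substitution $\bx=p\bx'$
gives $\fs^*_p(q)=\fs_p(q)-p^{-\nu}\fs_p(q/p)$. Now expand the product over $p$.

iii) By the above, $\fs_p^*(q)=1+O(p^{-2})$ uniformly in $q$. If $\fs_p^*(q)>0$,
compactness provides a primitive zero $(q,\bx)$ in $\Z_p^{n+1}$. It therefore
remains to consider finitely many primes $p$. The primitive zeros of $\bF$ in
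$\Z_p^{n+1}$ form a compact set. By (2.1) there is thus an integer $h=h(p)$ such
that, at each of them, some minor of order $R$ of $\partial\bF/\partial\bx$ has
valuation at most $h$. Let $(q,\bx)$ be such a zero. By Hensel's lemma, we can
change $q$ and the $k$ coordinates not involved in the minor by arbitrary
multiples of $p^{2h+1}$, and still complete them to a primitive zero. Hence
$\fs_p^*(q)\ge p^{-(2h+1)k}$, and the existence of a primitive zero depends only on
$q$ modulo $p^{2h+1}$. The last assertion follows from the Chinese remainder
theorem.
\qed

\medskip

The next statement is Birch's theorem in a shrinking box.

\begin{proposition}\label{single}
Let $q$ be a level and $q^{-1/(2d)}\le\epsilon\le1$. Let $\xi_0$ lie in a fixed
compact part of $V$, and let $w(\xi)=g((\xi-\xi_0)/\epsilon)$ for a test function
$g$. Then
$$
\sum_{\xi\in V_q}w(\xi)=\fS(q)q^\nu\int w\,d\sigma+O(q^{\nu-\eta}\epsilon^k).
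$$
In particular, the sum is $O(q^\nu\epsilon^k)$.
\end{proposition}

\pro
We may assume that $q$ is large. We are in the situation of Section~2, with
$\bE=\bF(q,\cdot)$, $\Phi=\Phi_{\xi_0,\epsilon}$ and the scalar matrices
$A=q\epsilon$ and $B=q^d\epsilon$. Thus $\det A/\det B=q^\nu\epsilon^k$. Take
$H=q^{1/8}$ and $H'=H\epsilon^{1-d}$, so that $H'\le H^5$ and $H^3H'\le q\epsilon$.
By Proposition~\ref{major}, the integral over $\fM(H,H')$ is the main term plus
$O(q^{\nu-K/16}\epsilon^k)$. The second alternative of Corollary~\ref{weyl2}, with
$P_1=q\epsilon$, places $\alpha$ in $\fM(H,H')$. Outside this set we therefore have
$S\ll(q\epsilon)^nH^{-K}\le q^{\nu+m-K/8}\epsilon^k$, which suffices.
\qed

\begin{lemma}\label{homothety}
Let $h(\xi)=\lambda\xi+{\bf c}$, where $\lambda>0$ and ${\bf c}\in\R^n$, be
different from the identity. A fixed compact set contains $O(q^{\nu-1/(2d)})$
points $\xi\in V_q$ with $h(\xi)\in V$, uniformly in $h$.
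\end{lemma}

\pro
The smooth complete intersection $X$ is irreducible, of degree $d^R>1$. Suppose
that $h$ maps its complex affine part into itself. Let $o$ be the fixed point of
$h$, or the point at infinity in the direction $\bf c$ if $\lambda=1$. The orbit of
any affine point $\xi\neq o$ of $X$ is an infinite subset of the line $o\xi$, so
this line lies in $X$. Then $X$ is contained in its tangent space at $o$, and is
therefore linear. This is a contradiction.

Hence $V\cap h^{-1}(V)$ is a real algebraic set of dimension at most $k-1$, defined
by equations of degree at most $d$. By Wongkew's theorem \cite{Wo}, the
$\epsilon$-neighbourhood of the part of such a set in a fixed ball has volume
$O(\epsilon^{n-k+1})$ for $\epsilon\le1$, uniformly in the coefficients. That part
is thus covered by $O(\epsilon^{1-k})$ balls of radius $\epsilon$ centred on it.
Take $\epsilon=q^{-1/(2d)}$. By Proposition~\ref{single}, each ball contains
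$O(q^\nu\epsilon^k)$ points of $V_q$.
\qed

\section{Counting pairs of close points}

For levels $q\le q'$, put $\chi(q,q')=1$ if there are positive integers $a,b$ with
$$
\max(a,b,|aq'-bq|)\le q^{1/(16d)},
$$
and $\chi(q,q')=0$ otherwise. The following theorem is the core of the paper.

\begin{theorem}\label{pairs}
Let $q\le q'$ be levels and let $0<\Delta\le1$. Suppose that $W=q\Delta$ satisfies
$W\ge q^{1/(2k)}$. Let $w(\xi,\xi')=g(\xi,(\xi'-\xi)/\Delta)$, where $g$ is a test
function on $\R^{2n}$. Then
$$
\begin{aligned}
\sum_{\substack{\xi\in V_q,\ \xi'\in V_{q'}\\ \xi\neq\xi'}}w(\xi,\xi')
={}&\fS(q)\fS(q')(qq')^\nu\iint w\,d\sigma\,d\sigma\\
&+O\Big((qq')^\nu\Delta^kW^{-\eta}+\chi(q,q')\,q^{\nu-1/(4d)}\Big).
\end{aligned}
$$
\end{theorem}

This section contains the estimates for exponential sums, and Section~6 finishes
the proof. We assume here that $q$ is large and that $q'\le q^{2d}$. Consider
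$$
S(\alpha,\alpha')=\sum_{\bx,\by\in\Z^n}w(\bx/q,\by/q')\,
e\big(\alpha\cdot\bF(q,\bx)+\alpha'\cdot\bF(q',\by)\big).
$$
This is the situation of Section~2, with $\Phi=\Phi_\Delta$ and
$$
A(\xi,\bz)=\big(q\xi,\,q'(\xi+\Delta\bz)\big),\qquad
B(\zeta,\zeta')=\big(q^d\zeta,\,q'^d(\zeta+\Delta\zeta')\big).
$$
Note that $|A^{-1}|,|B^{-1}|\ll1/W$.

Give $\R^2$ the euclidean norm of the vector $\big(x/q,\,(y/q'-x/q)/\Delta\big)$.
Let $(a,b)$, $(a',b')$ be a basis of $\Z^2$ realising the successive minima
$1/P_1\le1/P_2$, with $a\ge0$ and $ab'-a'b=1$. The unit ball has area $\pi q'W$,
and the standard basis vectors have norm $O(1/W)$. By Minkowski's second theorem
and the definition of the norm,
$$
\begin{gathered}
P_1P_2\asymp q'W,\qquad P_1\ge P_2\gg W,\\
a\le\frac q{P_1},\qquad |a'|\le\frac q{P_2},\qquad
|b|\le\frac{2q'}{P_1},\qquad |b'|\le\frac{2q'}{P_2},\\
|aq'-bq|\ll P_2,\qquad |a'q'-b'q|\ll P_1.
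\end{gathered}\leqno{(5.1)}
$$
Put $t_0=aq'-bq$. If $P_2\le q^{1/2}$, then $|t_0|<q$, which forces $a,b\ge1$.

We make the unimodular substitution
$$
\bx=a\bs+a'\bt,\qquad \by=b\bs+b'\bt,\qquad\mbox{so that}\quad \bt=a\by-b\bx.
$$
By (5.1), the weight becomes a test function of $(\bs/P_1,\bt/P_2)$. Set
$$
\Pi=(P_1P_2)^n,\qquad v=|\det B|^{-1}=\big((qq')^d\Delta\big)^{-R},
$$
$$
H_0=W^{1/(3m)},\qquad H_1=q^{1/(3m)},\qquad \fM=\fM(H_0,H_0).
$$
Then $H_0$ is at least a fixed positive power of $P_1$, and
$$
\Pi v\asymp|\det A/\det B|=(qq')^\nu\Delta^k,\qquad v\ge q^{-3m^2}. \leqno{(5.2)}
$$

Let $\cT$ be the set of $\bt$ occurring in the sum for which $\bt=0$ or
$(t_0,\bt)\in\cZ$. Let $S^\flat$ be the sum $S$ restricted to $\bt\notin\cT$. By
Lemma~\ref{rank},
$$
\card\cT\ll P_2^{k/(24m^3)},\qquad
S-S^\flat\ll P_1^n\card\cT\ll\Pi P_2^{-3k/4}. \leqno{(5.3)}
$$

Differencing the phase $d-j$ times in $\bs$ and $j$ times in $\bt$ gives
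$\gamma_j\cdot\bT_G$, where
$$
\gamma_j=a^{d-j}a'^j\alpha+b^{d-j}b'^j\alpha'\qquad(0\le j\le d).
$$
Denote by $\fB(H)$ the set of $(\alpha,\alpha')\in(\R/\Z)^{2R}$ such that
$\|\gamma_j\|\le HP_1^{j-d}P_2^{-j}$ for all $j$. Although the coefficients of the
$\gamma_j$ may be large, this set stays close to the origin.

\begin{lemma}\label{bohr}
If $1\le H\le W$, every point of $\fB(H)$ has a representative
$(\theta,\theta')\in\R^{2R}$ with $|B^t(\theta,\theta')|\ll H$. For every $H\ge1$,
the measure of $\fB(H)$ is $O(H^{R(d+1)}v)$.
\end{lemma}

\pro
Lift $(\alpha,\alpha')\in\fB(H)$ to $\R^{2R}$. For a binary form $C(s,t)$ of degree
$d$, put
$$
\Lambda(C)=C(a,a')\alpha+C(b,b')\alpha'.
$$
Since $\Lambda(s^{d-j}t^j)=\gamma_j$, we can write $\Lambda=\Lambda_0+\Lambda_1$,
where $\Lambda_0$ and $\Lambda_1$ are linear, $\Lambda_0$ maps integral forms to
$\Z^R$, and $|\Lambda_1(s^{d-j}t^j)|\le HP_1^{j-d}P_2^{-j}$. Define the size of a
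linear form $xs+yt$ to be $|x|/P_1+|y|/P_2$. On a product of $d$ linear forms,
$|\Lambda_1|$ is at most $H$ times the product of their sizes. By (5.1), the forms
$$
\lambda_1=b's-bt,\qquad \lambda_2=at-a's,\qquad \lambda_0=q\lambda_1+q'\lambda_2
$$
have sizes $O(1/W)$, $O(1/(q'\Delta))$ and $O(1)$ respectively.

The pair $(\lambda_1,\lambda_2)$ takes the value $(1,0)$ at $(a,a')$ and $(0,1)$ at
$(b,b')$. Hence $\Lambda(\lambda_1\lambda_2C)=0$ for every monomial $C$ of degree
$d-2$. It follows that $\Lambda_1(\lambda_1\lambda_2C)$ is an integer vector. Its
norm is $O(H/W^2)$, so it vanishes. Thus $\Lambda_1$ kills all multiples of
$\lambda_1\lambda_2$. Put $\theta=\Lambda_1(\lambda_1^d)$ and
$\theta'=\Lambda_1(\lambda_2^d)$. These are congruent to $\alpha$ and $\alpha'$,
and
$$
B^t(\theta,\theta')=\big(q^d\theta+q'^d\theta',\ \Delta q'^d\theta'\big)
=\big(\Lambda_1(\lambda_0^d),\ q'\Delta\,\Lambda_1(\lambda_0^{d-1}\lambda_2)\big)
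\ll H.
$$

In particular, $\fB(1)$ has measure $O(v)$. For any $H\ge1$, cut the range of each
coordinate of each $\gamma_j$ into intervals of length $P_1^{j-d}P_2^{-j}$. This
covers $\fB(H)$ by $O(H^{R(d+1)})$ translates of $\fB(1)$.
\qed

\begin{lemma}\label{low}
Let $H_0\le H\le P_2$. Then $S^\flat\ll\Pi H^{-K}$ outside a set of measure
$O(H^{3m^2}v)$. For $H=H_0$, this set is contained in $\fM$.
\end{lemma}

\pro
By (5.3) it suffices to treat $S$. Apply Corollary~\ref{weyl2} with $u=2$ to each
$\gamma_j$. If $S\ll\Pi H^{-K}$ fails, we obtain $d+1$ integers. Since
$(d+1)/(2m)\le2/3$, their product $r$ satisfies
$$
r\ll H^{2/3},\qquad (r\alpha,r\alpha')\in\fB\big(O(H^{2/3})\big).
$$
Multiplication by $r$ preserves the Haar measure. Both assertions now follow from
Lemma~\ref{bohr}.
\qed

\medskip

When $P_2$ is small this saving is not sufficient. We then work with the long
variable $\bs$ alone.

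\begin{lemma}\label{high}
Let $P_2<H\le H_1$. Then $S^\flat\ll\Pi H^{-K}$ outside a set of measure
$O(H^{3m^2}v)$.
\end{lemma}

\pro
Here $a,b\ge1$, and (5.1) gives $P_1\ge q/H$ and $a\le H$. Fix $\bt\notin\cT$, put
$\bu=(t_0,\bt)$, and let $S_\bt$ be the corresponding sum over $\bs$. We shall show
that $S_\bt\ll P_1^nH^{-K}$, unless $(\alpha,\alpha')$ lies in a small set
independent of $\bt$. Lift $(\alpha,\alpha')$ to $\R^{2R}$. By
Corollary~\ref{weyl2}, we may assume that
$$
\gamma_0={\bf j}/r+\beta,\qquad {\bf j}\in\Z^R,\quad 1\le r\le H,\quad
|r\beta|\le HP_1^{-d}. \leqno{(5.4)}
$$
Since $(aq',a\by)=(bq,b\bx)+\bu$, the phase equals
$$
a^{-d}\gamma_0\cdot\bF(q,\bx)
+a^{-d}\alpha'\cdot\big(\bF((bq,b\bx)+\bu)-\bF(bq,b\bx)\big). \leqno{(5.5)}
$$
The second term has degree at most $d-1$ in $\bs$, and its $(d-1)$-fold difference
is $a^{-d}(ab)^{d-1}\alpha'\cdot\bT_\bu$. The coefficients of $\bT_\bu$ are $O(H)$.
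They are integers, because the part of $\bF$ linear in $x_0$ has integer
coefficients after substituting $x_0=q$ or $x_0=q'$, hence also $x_0=t_0$.

We next absorb the first term of (5.5) into the weight. Put
$$
D=ra^{d-1}\le H^d,\qquad L=\lfloor P_1H^{-2d}\rfloor.
$$
We have $L\ge H$, since $P_1\gg qW/H$ and $H^{2d+2}\le q$. Using the residue
classes modulo $D$ and the translates of $g_0$, split $S_\bt$ into $O((P_1/L)^n)$
sums, in each of which $\bs=\bs_0+D\bz$ and $\bz$ carries the additional weight
$g_0(\bz/L)$. In each of them $\bx$ is constant modulo $ra^d$, so
$e({\bf j}\cdot\bF(q,\bx)/(ra^d))$ is constant. What remains of the first term is
$(q/a)^d\beta\cdot\ff(\bx/q)$. Now $\bx/q$ is bounded, and its derivative with
respect to $\bz/L$ is $aDL/q\le H^{-d}aP_1/q\le1$. So all derivatives of this
remaining term with respect to $\bz/L$ are
$$
\ll\Big(\frac qa\Big)^d\frac H{P_1^d}\cdot\frac{aP_1}{qH^d}
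=\Big(\frac q{aP_1H}\Big)^{d-1}\le1.
$$
Its exponential can therefore be included in a test function of $\bz/L$.

Apply Proposition~\ref{weyl} to each of the sums over $\bz$, with $\ell=d-1$,
$\bT=\bT_\bu$, $\kappa=\rho$, $U=H$ and $\gamma=E_r\alpha'$. Here
$E_r=a^{-d}(abD)^{d-1}$ is a positive integer that does not depend on $\bt$. If
alternative (i) holds for all these sums, then $S_\bt\ll P_1^nH^{-K}$. Otherwise
there is a positive integer $r'$ with
$$
r'\ll H^{R(d-1)},\qquad \|r'E_r\alpha'\|\ll H^{(R+2d)(d-1)}P_1^{1-d}.
\leqno{(5.6)}
$$

For given $r$ and $r'$, the map $(\alpha,\alpha')\mapsto(r\gamma_0,r'E_r\alpha')$
is a surjective endomorphism of the torus, and so preserves the Haar measure.
Hence the points satisfying (5.4) and (5.6) for some $r,r'$ form a set of measure
$$
\ll H^{1+R(d-1)}\Big(H^{1+(R+2d)(d-1)}P_1^{1-2d}\Big)^R.
$$
Finally $v^{-1/R}\le(q'W)^{2d-1}\ll(HP_1)^{2d-1}$. The measure is therefore
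$O(H^Jv)$, with $J=1+(R+R^2)(d-1)+2Rd^2\le3m^2$.
\qed

\section{End of the proof of Theorem~\ref{pairs}}

Suppose first that $q'>q^{2d}$. Then $\Delta\ge1/q\ge q'^{-1/(2d)}$, and we can
apply Proposition~\ref{single} to the sum over $\xi'$, for each $\xi$. By
Lemma~\ref{smooth}, the main term is $\fS(q')q'^\nu\Delta^k$ times a test function
of $\xi$. We sum it over $V_q$ by Proposition~\ref{single} with $\epsilon=1$. The
total error is $O((qq')^\nu\Delta^kq^{-\eta})$. It also absorbs the $O(q^\nu)$
terms with $\xi=\xi'$, because $q'^\nu\Delta^k\ge q^{4\nu-k}\ge q^\eta$.

Now let $q'\le q^{2d}$. The theorem is trivial for bounded $q$, so the results of
Section~5 are available. The complete sums attached to $S$ are
$\cG_q(\alpha)\cG_{q'}(\alpha')$. By Lemma~\ref{series}, they satisfy the
hypothesis of Proposition~\ref{major}, and their sum is $\fS(q)\fS(q')$. That
proposition, together with (5.2), (5.3) and the bound $O(H_0^{4R+1}v)$ for the
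measure of $\fM$, gives
$$
\int_\fM S^\flat=\fS(q)\fS(q')(qq')^\nu\iint w\,d\sigma\,d\sigma
+O\big(\Pi vH_0^{-K/2}\big).
$$
Outside $\fM$ we have $S^\flat\ll\Pi H_0^{-K}$. We dissect the complement of $\fM$
dyadically according to the size of $|S^\flat|$, and use Lemmas~\ref{low}
and~\ref{high} for $H_0\le H\le H_1$. This yields
$$
\int_{\fM^c}|S^\flat|\ll\Pi\big(vH_0^{3m^2-K}+H_1^{-K}\big)\ll\Pi vH_0^{-K/3},
$$
since $v\ge H_1^{-9m^3}$ and $K\ge16m^3$. As $H_0^{-K/3}=W^{-\eta}$, we have proved
the formula of the theorem for the sum over the pairs with $\bt\notin\cT$. Two
corrections remain to be made.

First, we must remove the pairs with $\xi=\xi'$ and $\bt\notin\cT$. For these,
$\bt=t_0\xi$ is non-zero, so $\bt$ determines $\xi$. As $P_1\gg q^{1/2}$, their
number is
$$
\ll P_2^n\ll\Pi q^{-k/2}\le\Pi vW^{-\eta}.
$$

Second, we must add the pairs with $\xi\ne\xi'$ and $\bt\in\cT$. If
$P_2\ge q^{6m^2/k}$, then by (5.2) and (5.3) their number is
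$$
\ll\Pi P_2^{-3k/4}\le\Pi vP_2^{-k/4}\ll\Pi vW^{-\eta}.
$$
If $P_2<q^{6m^2/k}$, then $a,b\ge1$, and $a,b,|t_0|\ll P_2$ by (5.1). Hence
$\chi(q,q')=1$. For a given $\bt$ we have
$$
\xi'=h(\xi)=\frac{bq\,\xi+\bt}{aq'},
$$
and $h$ is not the identity, because $\xi\neq\xi'$. By Lemma~\ref{homothety} and
(5.3), the number of these pairs is
$$
\ll P_2^{k/(24m^3)}q^{\nu-1/(2d)}\le q^{\nu+1/(4m)-1/(2d)}\le q^{\nu-1/(4d)}.
$$
Theorem~\ref{pairs} is proved. \qed

\section{Proofs of the main theorems}

Fix non-negative test functions $\phi$ and $\omega$ on $\R^n$, and write
$\langle Z\rangle=\int Z\omega\,d\sigma$. For a level $q$ and $0<\delta\le1$, put
$M=q^\nu\delta^k$ and define functions on $V$ by
$$
Z_{q,\delta}(\xi)=\sum_{\xi'\in V_q}\phi\Big(\frac{\xi'-\xi}\delta\Big),\qquad
\bar Z_{q,\delta}(\xi)=\fS(q)q^\nu\int\phi\Big(\frac{\xi'-\xi}\delta\Big)\,
d\sigma(\xi'),
$$
and $Y_{q,\delta}=Z_{q,\delta}-\bar Z_{q,\delta}$. Let
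$c_\phi(\xi)=\int\phi\,d\sigma_{\Phi_{\xi,0}}$. The proof of Lemma~\ref{smooth}
shows that, uniformly in $q$ and on compact sets,
$$
\bar Z_{q,\delta}=\fS(q)M\big(c_\phi+o(1)\big)\qquad\mbox{as }\delta\to0.
\leqno{(7.1)}
$$
The characteristic function of $\{|\bz|<1\}$ lies between two functions
$\phi^\pm$ for which $c_{\phi^\pm}/c$ and $c_{(\phi^\pm)^2}/c$ are uniformly as
close to $1$ as we wish. In this way we shall pass from smooth counts to sharp
ones, using countably many $\phi$ and $\omega$.

\begin{lemma}\label{cov}
{\rm (i)} We have $\langle Y_{q,\delta}\rangle\ll Mq^{-\eta}$ and
$\langle Z_{q,\delta}+\bar Z_{q,\delta}\rangle\ll M$.

{\rm (ii)} Let $q'\ge q$ be a level, $0<\delta'\le1$ and $M'=q'^\nu\delta'^k$. Put
$$
\cK(\xi_1,\xi_2)=\int\phi\Big(\frac{\xi_1-\xi}\delta\Big)
\phi\Big(\frac{\xi_2-\xi}{\delta'}\Big)\omega(\xi)\,d\sigma(\xi).
$$
If $M\ge q^{-3/2}$, then $q\delta\ge q^{1/(2k)}$, and
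$$
\langle Y_{q,\delta}Y_{q',\delta'}\rangle=\sum_{\xi\in V_q\cap V_{q'}}\cK(\xi,\xi)
+O\big(MM'(q\delta)^{-\eta}+\chi(q,q')Mq^{-1/(4d)}\big).
$$
\end{lemma}

\pro
i) By Lemma~\ref{smooth}, $\langle Z_{q,\delta}\rangle$ is the sum over $V_q$ of
$\delta^k$ times a test function. Apply Proposition~\ref{single} with
$\epsilon=1$. Its main term is $\langle\bar Z_{q,\delta}\rangle$.

ii) We have $(q\delta)^k=Mq^{R(d-1)}\ge q^{1/2}$ by (1.1). In abbreviated notation,
$$
\langle YY'\rangle=\langle ZZ'\rangle-\langle\bar Z\bar Z'\rangle
-\langle Y\bar Z'\rangle-\langle\bar ZY'\rangle.
$$
By Lemma~\ref{smooth}, $\omega\bar Z/M$ and $\omega\bar Z'/M'$ are test functions.
Hence the last two terms are $O(MM'q^{-\eta})$, by (i). Next,
$\langle ZZ'\rangle$ is the sum of $\cK$ over $V_q\times V_{q'}$. Put
$\Delta=\max(\delta,\delta')$. We claim that on $V\times V$,
$$
\cK(\xi_1,\xi_2)=\min(\delta,\delta')^k\,g\big(\xi_1,(\xi_2-\xi_1)/\Delta\big)
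$$
for a test function $g$. If $\delta\le\delta'$, this is Lemma~\ref{smooth} for the
function $\omega(\xi_1+\delta\bz)\phi(-\bz)\phi(\zeta-\delta\bz/\Delta)$ of
$(\xi_1,\bz,\zeta)$. If $\delta>\delta'$, exchange the roles of the two points and
then substitute $\xi_2=\xi_1+\Delta\zeta$. Theorem~\ref{pairs} now applies to the
terms with $\xi_1\ne\xi_2$, and its main term is $\langle\bar Z\bar Z'\rangle$.
\qed

\subsection{Proof of Theorem 1.2}

We first add up the covariances.

\begin{lemma}\label{sum}
There is $\epsilon_0\in(0,1/2)$ with the following property. Let $q$ range over
any finite set of positive integers, and let $0<\delta_q\le1$. Put
$M_q=q^\nu\delta_q^k$ and $\Sigma=\sum M_q$. Then
$$
\Big\langle\Big|\sum_qY_{q,\delta_q}\Big|\Big\rangle\ll\Sigma^{1-\epsilon_0}.
$$
\end{lemma}

\pro
By Lemma~\ref{cov}(i), we may assume that $\Sigma\ge1$, and we may discard the $q$
with $M_q<q^{-3/2}$ at a cost $O(1)$. We estimate the mean square of the remaining
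sum by Lemma~\ref{cov}(ii).

Write $q=jq_0$ and $q'=j'q_0$, where $q_0=\gcd(q,q')$. Then
$V_q\cap V_{q'}=V_{q_0}$, so the sum of the $\cK(\xi,\xi)$ is
$$
\ll q_0^\nu(\delta_q\delta_{q'})^{k/2}=(jj')^{-\nu/2}(M_qM_{q'})^{1/2}.
$$
Summing over $q_0$ by Cauchy's inequality, and then over $j$ and $j'$, gives
$O(\Sigma)$. For a given $q$, there are $O(q^{3/(16d)})$ integers $q'$ with
$\chi(q,q')=1$, so the terms involving $\chi$ also contribute $O(\Sigma)$.
Since $M_q\le q^\nu$, the other error terms contribute
$$
\ll\Sigma\sum_qM_q\,q^{-\eta/(2k)}
\ll\Sigma\big(T^{\nu+1}+\Sigma T^{-\eta/(2k)}\big)
$$
for any $T\ge1$. Take $T=\Sigma^{1/(\nu+2)}$ and apply Cauchy's inequality.
\qed

\medskip

Put $\delta_q=\psi(q)/q$. There is no primitive solution with $q\notin\cA$, and
finitely many $q$ may be ignored. So we let $q$ range over the elements of $\cA$
with $0<\delta_q\le1$. Set
$$
\Sigma(Q)=\sum_{q\le Q}M_q,\qquad \Psi(Q)=\sum_{q\le Q}\fS^*(q)M_q,\qquad
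Z^*_Q=\sum_{q\le Q}\sum_{j|q}\mu(j)Z_{q/j,\delta_q},
$$
and define $\bar Z_Q^*$ similarly from $\bar Z$. Note that
$M_q=\psi(q)^kq^{-R(d-1)}$. By M\"obius inversion, $Z_Q^*$ is the count of
primitive points weighted by $\phi$, so it is non-decreasing in $Q$. By
Lemma~\ref{series} and (7.1), we have $\Psi(Q)\asymp\Sigma(Q)\to\infty$ and
$\bar Z_Q^*=(c_\phi+o(1))\Psi(Q)$. Applying Lemma~\ref{sum} for each fixed $j$, we
find
$$
\langle|Z_Q^*-\bar Z_Q^*|\rangle\ll\sum_{j\ge1}\big(j^{-\nu}\Sigma(Q)\big)^{1-\epsilon_0}
\ll\Sigma(Q)^{1-\epsilon_0}.
$$

For $i\ge1$, let $I_i$ be the interval of integers $Q$ with
$i\le\Sigma(Q)^{\epsilon_0/2}<i+1$. At the endpoints of a non-empty $I_i$, we have
$\langle|Z_Q^*-\bar Z_Q^*|\rangle/\Psi(Q)\ll i^{-2}$, which is summable. Hence
$Z_Q^*/\Psi(Q)$ tends to $c_\phi$ along the endpoints, almost everywhere on
$\{\omega>0\}$. The ratio of the values of $\Psi$ at the two endpoints of $I_i$
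tends to $1$. As $Z_Q^*$ is non-decreasing, the convergence holds along all $Q$.
Passing to the sharp count proves Theorem~\ref{thm2}.

\subsection{Proof of Theorem 1.1}

Suppose that (1.2) holds. Since $k/2\ge R(d-1)$, it also holds for the smaller
function $\min(\psi(q),q^{1/2})$. Theorem~\ref{thm2}, applied to this function,
gives infinitely many solutions for almost every $\xi$.

Suppose that the series converges. Then $\delta_q=\psi(q)/q$ is at most $1$ for
all large $q\in\cA$. By Lemma~\ref{cov}(i), the points of a compact part of $V$
lying within $\delta_q$ of $V_q$ form a set of measure
$O(\psi(q)^kq^{-R(d-1)})$. The Borel--Cantelli lemma finishes the proof.

\subsection{Proof of Theorem 1.3}

For (i), we use Lemma~\ref{cov} with $q'=q$ and $\delta'=\delta$. The sum of the
$\cK(\xi,\xi)$ is then the quantity $\langle Z\rangle$ formed with $\phi^2$ in
place of $\phi$. We also have $\langle Y\bar Z\rangle\ll M^2q^{-\eta}$. Since
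$M\gg1$, it follows from (7.1) that
$$
\langle Z^2\rangle=\fS(q)^2M^2\langle c_\phi^2\rangle
+\fS(q)M\langle c_{\phi^2}\rangle+o(M^2).
$$
Approximating $c$ uniformly by smooth functions on the support of $\omega$, we
deduce from Lemma~\ref{cov}(i) that
$$
\langle cZ\rangle=\fS(q)M\langle c\,c_\phi\rangle+o(M).
$$
The left-hand sides of these two formulas are monotone in $\phi$. They therefore
remain true with $N_q(\cdot,\delta)$ in place of $Z$, and $c$ in place of $c_\phi$
and $c_{\phi^2}$. Expanding the square gives (i).

For (ii), note that $\vartheta\eta=16d/9\ge d+1$ and that
$M\ge q^{\vartheta k-m}\ge q^{d+1}$. Lemma~\ref{cov} thus gives
$$
\big\langle(Y_{q,\delta}/M)^2\big\rangle\ll M^{-1}+(q\delta)^{-\eta}\ll q^{-d-1}.
$$
Being non-singular, $\bF$ involves $x_0$. So there are fixed integers $c_0\ne0$
and $1\le j\le d$ such that $c_0q^j\in\Z$ for every level $q$. Hence the sum of
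$q^{-d-1}$ over all levels converges, and $Y_{q,\delta}/M$ tends to $0$ almost
everywhere on $\{\omega>0\}$. By (7.1) and the passage to the sharp count, this
proves (ii).

\end{document}
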